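# Minkowski content of critical loop soup clusters and the excursion decomposition of the free field in dimensions three, four and five

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the scaling limit of the sign clusters of the Gaussian free field on the metric graph of $\mathbb Z^d$, $d\in\{3,4,5\}$. We show that every limiting cluster has a positive and finite Minkowski content in dimension $d/2+1$. Summing these contents with independent random signs gives the continuum Gaussian free field, which confirms a prediction of Werner. We also prove that the counting measures of the lattice clusters converge to the contents, and that the cluster volume has a pure power tail. This tail was previously known only up to constants.

## 1 Introduction

Brownian motion can be cut at its zeros into excursions, and it is recovered from them by tossing a coin for each sign. It is far from obvious that the continuum Gaussian free field (GFF) admits such a description, since it has no pointwise values. In 2016, Lupu [Lup] found the right discrete setting. On a metric graph, the sign clusters of the GFF are the clusters of the loop soup of intensity $1/2$, and their signs are independent.

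In the plane, the passage to the continuum is well understood. Aru, Lupu and Sepúlveda [ALS] proved that the GFF is a sum of Minkowski contents of random sets, taken with independent signs. Their argument relies on planar tools such as conformal loop ensembles. For $d\in\{3,4,5\}$, Werner [W1] predicted that the clusters have a scaling limit of dimension $d/2+1$, and that the continuum GFF is again a signed sum of natural measures on the limiting clusters.

The first half of this prediction is now a theorem. The order of the one-arm probability was found through the works of Ding and Wirth [DW], Drewitz, Prévost and Rodriguez [DPR1], and Cai and Ding [CD1]. Up-to-constant estimates on cluster volumes followed in [CD3, DPR2]. Recently, Cai and Ding [CD4] proved that the clusters converge as sets to a conformally invariant limit, whose elements have box-counting dimension $d/2+1$. The remarks after Theorem 1.3 of [CD4] also report work on the Hausdorff dimension of subsequential limits.

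These results do not say whether the limiting sets determine a field. It is not hard to extract subsequential limits of the measures that the lattice field puts on its clusters. A priori, however, these measures could carry randomness that is invisible in the sets, or vanish on parts of them. This is a real concern, because the limiting clusters themselves are not determined by the limiting loops [CD4].

Here we identify these measures with the Minkowski contents of the clusters, and obtain the decomposition of the GFF. We follow the strategy by which Hernández-Torres, Li and Shiraishi [HLS] identified the occupation measure of three-dimensional loop-erased random walk with its Minkowski content.

### 1.1 Main results

We first fix some notation. Throughout, $d\in\{3,4,5\}$ and
$$\beta=\frac d2+1,\qquad \alpha=d-\beta=\frac d2-1 .$$
Let $\widetilde{\mathbb Z}^d\subset\mathbb R^d$ be the union of the edges of $\mathbb Z^d$. Let $\phi$ be the GFF on $\widetilde{\mathbb Z}^d$ whose covariance on vertices is the Green's function $G$ of simple random walk. We write $\mathcal G(x,y)=\frac d2\Gamma(\frac d2-1)\pi^{-d/2}|x-y|^{2-d}$ for the limit of $G$ under scaling, and set
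$$\kappa=\sqrt{2/(\pi G(0,0))}.$$

A **cluster** is a connected component $\mathcal C$ of $\{\phi\neq0\}$, and $\sigma_{\mathcal C}$ is its sign. For $\delta>0$, define the **mass measure** and the **counting measure** of $\mathcal C$ by
$$\mu_{\mathcal C}(f)=\delta^\beta\sum_{x\in\mathcal C\cap\mathbb Z^d}|\phi_x|f(\delta x),\qquad \lambda_{\mathcal C}(f)=\delta^\beta\sum_{x\in\mathcal C\cap\mathbb Z^d}f(\delta x).$$
The rescaled field is
$$\Phi_\delta(f)=\delta^\beta\sum_{x\in\mathbb Z^d}\phi_xf(\delta x)=\sum_{\mathcal C}\sigma_{\mathcal C}\mu_{\mathcal C}(f).$$

Diameters are taken in the $\ell^\infty$ norm. Let $\mathfrak C_\delta(r)$ be the set of clusters with $\operatorname{diam}(\delta\mathcal C)>r$. Let $\mathfrak C_\delta(R,r)$ consist of those which also satisfy $\delta\mathcal C\subset(-R,R)^d$. We write $\mathfrak K$ for the limiting family of compact sets constructed in [CD4], and $\mathfrak K(R,r)$ for the corresponding subfamily; see Subsection 2.3.

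For a bounded set $K$, let $B(K,\varepsilon)=\{z:\operatorname{dist}(z,K)\le\varepsilon\}$ be its Euclidean neighborhood, and put
$$\nu_{K,\varepsilon}(dz)=\varepsilon^{\beta-d}\,1_{B(K,\varepsilon)}(z)\,dz .$$
The weak limit of $\nu_{K,\varepsilon}$ as $\varepsilon\to0$, when it exists, is the **Minkowski content measure** of $K$. Its total mass is $\operatorname{Cont}_\beta(K)$.

**Theorem 1.1.** *Almost surely, every $K\in\mathfrak K$ has a Minkowski content measure $\nu_K$. This measure is finite and non-atomic, and its support is $K$. In particular, $0<\operatorname{Cont}_\beta(K)<\infty$.*

We now turn to the field. Given $\mathfrak K$, let $(\sigma_K)$ be independent fair signs. We say that two finite families are close if they can be matched bijectively so that matched entries are close. Sets are compared in the Hausdorff distance, and measures in the weak topology.

**Theorem 1.2.** *There exists $c_0=c_0(d)\in(0,\infty)$ such that the following holds for every $s>d/2$.*

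*(i) For any enumeration of $\mathfrak K$ chosen independently of the signs, the series*
$$\Phi=c_0\sum_{K\in\mathfrak K}\sigma_K\nu_K$$
*converges in $H^{-s}_{\rm loc}(\mathbb R^d)$, almost surely and in $L^2$. Its sum is the GFF on $\mathbb R^d$ with covariance $\mathcal G$.*

*(ii) For all $R,r>0$, as $\delta\to0$,*
$$\Big(\Phi_\delta,\ \big\{(\delta\mathcal C,\sigma_{\mathcal C},\mu_{\mathcal C},\lambda_{\mathcal C})\big\}_{\mathcal C\in\mathfrak C_\delta(R,r)}\Big)\xrightarrow{\ \rm w\ }\Big(\Phi,\ \big\{(K,\sigma_K,c_0\nu_K,\kappa c_0\nu_K)\big\}_{K\in\mathfrak K(R,r)}\Big).$$

The convergence of counting measures sharpens the volume estimates of [CD3, DPR2]. Let $|\mathcal C_0|$ be the number of vertices in the cluster of the origin.

**Theorem 1.3.** *There exists $c_1=c_1(d)\in(0,\infty)$ such that*
$$P\big(|\mathcal C_0|\ge n\big)=c_1\,n^{-\frac{d-2}{d+2}}\,[1+o(1)]\qquad\text{as }n\to\infty .$$

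Joint convergence with the field also gives the near-critical scaling limit of the level sets.

**Corollary 1.4.** *Fix $t\in\mathbb R$ and $R,r>0$. Consider the components of $\{\phi>t\delta^\alpha\}$, rescaled by $\delta$, which lie in $(-R,R)^d$ and have diameter larger than $r$. Together with their counting measures, they converge in law as $\delta\to0$. The limit is the law of $\{(K,\kappa c_0\nu_K):K\in\mathfrak K(R,r),\ \sigma_K=1\}$ weighted by*
$$\exp\Big(t\Phi(g)-\tfrac{t^2}2\operatorname{Var}\Phi(g)\Big),\qquad g=\frac{\Delta\chi}{2d}.$$
*Here $\chi\in C_c^\infty(\mathbb R^d)$ is any function equal to $1$ near $[-R,R]^d$.*

**Remark 1.5.** 1) The decomposition is Möbius covariant; see Corollary 6.1.

2) Besides classical facts, we use three results from the preprints [CD1, CD4], stated in Theorem 2.1. Sections 3 and 4 use only the first of them, the crossing estimate.

3) We do not compute $c_0$, and we do not decide whether $\mathfrak K$ is a function of $\Phi$.

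### 1.2 Proof overview

As in [HLS], we compare the volume of a neighborhood with an occupation measure, and we do so on the lattice. Asymptotic independence at two distant points reduces the comparison to a one-point quantity. That quantity is shown to converge by comparing scales. Related second moment arguments appear in [GPS, LS].

In [HLS], the asymptotic independence comes from a coupling of loop-erased walks. Here it comes from Dynkin's isomorphism. When a cluster is weighted by its mass at $x$ and $y$, it becomes the cluster of one Brownian path from $x$ to $y$ in an independent loop soup. This point of view on conditioned clusters is developed by Werner in [W2].

The description applies to points, but not to small balls that the cluster is conditioned to hit. We therefore rewrite the neighborhood volume as an integral against the mass measure. Each point of the neighborhood shares its volume among the nearby vertices of the cluster, in proportion to their mass.

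This only works if a cluster that comes near a point also has mass there, and proving this is the main difficulty. We proceed in three steps.

- A sign symmetry and the Cameron–Martin theorem show that a cluster crossing an annulus has either mass or capacity.
- A set of substantial capacity is hit by a large loop.
- A large loop carries mass, by Dynkin's isomorphism again.

The use of harmonic averages along an exploration goes back to [LW, DW]. Bounds in the spirit of Lemma 3.3 appear in [CD2], and the interplay between capacity and large loops is central in [DPR1].

### 1.3 Organization of this work

Section 2 collects notation and known facts. Section 3 proves that crossing clusters have mass. Section 4 contains the two-point estimates, and Section 5 the one-point estimate. The main results are proved in Section 6.

The letters $c,C$ denote positive constants whose values may change between occurrences. They depend only on $d$ unless we say otherwise. Constants with subscripts are fixed.

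## 2 Notation and some useful facts

### 2.1 General notation

For $z\in\mathbb R^d$, let $\Lambda_n(z)$ be the set of vertices within $\ell^\infty$ distance $n$ of $z$, and let $\Lambda_n=\Lambda_n(0)$. When a box is used as a domain, it also includes the open edges incident to its vertices. A connected set **crosses** $(x;n,N)$ if it contains a vertex of $\Lambda_n(x)$ and a vertex outside $\Lambda_N(x)$. We omit $x$ when $x=0$.

Let $X$ be Brownian motion on $\widetilde{\mathbb Z}^d$, with law $P_x$. Its local times are normalized so that, on the clock given by the total local time at vertices, $X$ is simple random walk with jump rate one. The Dirichlet form is $\mathcal E(u)=\frac1{2d}\int|u'|^2$.

For an open set $U$, let $T_U$ be the exit time and $G_U$ the killed Green's function. For a finite set $V$ of vertices, let $\tau_V$ be the hitting time, $e_V$ the equilibrium measure and $\operatorname{cap}(V)$ the capacity. Then
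$$P_x(\tau_V<\infty)=\sum_vG(x,v)e_V(v).$$
By the capacity of a cluster we mean that of its vertex set.

We write $\ell_\gamma$ for the local time field of a path or loop $\gamma$. For the Brownian paths and loops used below, $\{\ell_\gamma>0\}$ is a.s. connected. It contains all vertices visited by $\gamma$, except possibly the terminal point.

The clusters of a continuous function $\omega\ge0$ on $\widetilde{\mathbb Z}^d$ are the components of $\{\omega>0\}$. We write $\mathcal C_x(\omega)$ for the one containing $x$. The **mass** of a set $A$ is
$$\mathfrak m(A)=\sum_{v\in A\cap\mathbb Z^d}\sqrt{2\omega(v)} .$$
Both $\mathcal C_x(\omega)$ and $\mathfrak m(A)$ increase with $\omega$.

Let $\Pi$ be the loop measure of $X$, and let $\mathcal L$ be the Poisson process with intensity $\Pi/2$. We write $\mathcal L_U$ for the loops contained in $U$, and $\omega_U$ for their occupation field. The occupation field of $\mathcal L$ is $\omega_*$. A **sub-soup** consists of the loops of $\mathcal L$ that belong to a deterministic set of loops. Its clusters are the components of the union of the sets $\{\ell_\gamma>0\}$ over its loops.

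### 2.2 Isomorphisms and the Markov property

We use the following three facts.

**Lupu's coupling** [Lup]. The clusters of $\mathcal L_U$ are those of $\omega_U$. Giving them independent fair signs turns $\sqrt{2\omega_U}$ into the GFF on $U$ with zero boundary values. In particular, we may take $\omega_*=\phi^2/2$.

**Strong Markov property** [Lup, LW]. Suppose that a compact set is revealed by exploring the field from deterministic vertices. Given what has been revealed, the field on the unexplored region is the harmonic extension of the boundary values plus an independent zero-boundary GFF. Similarly, given the clusters of some vertices in a sub-soup, the remaining loops form a Poisson process whose intensity is restricted to loops avoiding these clusters.

**Dynkin's isomorphism** [Dyn], [MR, Chapter 8]. For vertices $x,y\in U$, define a measure on paths by
$$\mathsf p^U_{xy}(F)=E_x\int_0^{T_U}F(X[0,t])\,d_t\ell_{X[0,t]}(y).$$
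It has total mass $G_U(x,y)$, and its time reversal is $\mathsf p^U_{yx}$. For the zero-boundary field in $U$ and any bounded $F$,
$$E\big[|\phi_x||\phi_y|1_{\{y\in\mathcal C_x\}}F(\omega_U)\big]=E\big[\phi_x\phi_yF(\omega_U)\big]=\int\mathsf p^U_{xy}(d\gamma)\,E\big[F(\omega_U+\ell_\gamma)\big].\tag{2.1}$$
The first equality follows from Lupu's coupling, and the second is Dynkin's.

Taking $F=1$ and using $G(x,y)\le C(1+|x-y|)^{2-d}$, we get, for bounded $f$ with compact support and $\delta\le1$,
$$E\sum_{\mathcal C}\mu_{\mathcal C}(f)^2=\delta^{2\beta}\sum_{x,y}f(\delta x)f(\delta y)G(x,y)\le C(f).\tag{2.2}$$

### 2.3 The scaling limit of the clusters

Let $\rho(n,N)$ be the probability that some cluster of $\mathcal L$ crosses $(n,N)$.

**Theorem 2.1** (Cai and Ding). *Let $d\in\{3,4,5\}$.*

*(a) [CD1] For $1\le n\le N$, one has $c(n/N)^\alpha\le\rho(n,N)\le C(n/N)^\alpha$.*

*(b) [CD4, Theorem 1.1] There is a random family of subsets of $\mathbb R^d$, obtained by gluing clusters of the Brownian loop soup, whose law is Möbius invariant. For all $R,r>0$, as $\delta\to0$, the family $\{\delta\mathcal C:\mathcal C\in\mathfrak C_\delta(R,r)\}$ converges in law to the finite family of its elements that lie in $(-R,R)^d$ and have diameter larger than $r$.*

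*(c) [CD4, Theorem 1.4] The limit $\xi=\lim_{N\to\infty}N^\alpha P(\operatorname{diam}\mathcal C_0\ge N)$ exists.*

The one-arm bounds of [DW, CD1] give $\xi\in(0,\infty)$. We let $\mathfrak K$ be the family of closures of the bounded sets in (b).

For given $R$ and $r$, almost surely no $K\in\mathfrak K$ has $\operatorname{diam}K=r$ or $\max_{z\in K}|z|_\infty=R$. Indeed, these events can have positive probability for only countably many values, and by dilation invariance their probabilities do not depend on the value. Hence restriction to $\mathfrak K(R,r)$ is a.s. a continuous operation.

### 2.4 Up-to-constant estimates

Fix $k_0\ge4$ such that $\rho(n,k_0n)\le1/4$ for all $n\ge1$, and set $L=5k_0^2$.

**Lemma 2.2.** *In any sub-soup, the number $\mathcal N$ of clusters crossing $(x;n,N)$ satisfies $P(\mathcal N\ge k)\le\rho(n,N)^k$. For $C\le s\le R$, the number of clusters of diameter larger than $s$ that meet $\Lambda_R$ has $L^2$ norm at most $C(R/s)^d$.*

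*Proof.* Reveal the clusters of the vertices of $\Lambda_n(x)$ one at a time. Whenever a crossing cluster has been found, the remaining loops are dominated by $\mathcal L$. Another crossing cluster therefore exists with conditional probability at most $\rho(n,N)$. For the second claim, cover $\Lambda_{R+1}$ by boxes of radius $s/(4k_0)$ and apply the first claim to each of them. ∎

Let $s\ge1$ and $R\ge4s$. Let $z$ be a vertex, and let $A\subset\Lambda_s(z)$ be a set of vertices. A loop that visits $A$ and leaves $\Lambda_R(z)$ makes one or more **passages**. A passage starts at the first visit to $A$ after a visit to the complement of $\Lambda_R(z)$, and ends at the next exit from $\Lambda_R(z)$.

**Lemma 2.3.** *(i) For $A=\Lambda_s(z)$ and any $F\ge0$,*
$$\int\Pi(d\wp)\sum_{\gamma\text{ passage of }\wp}F(\gamma)\le C\Big(\frac sR\Big)^{d-2}\max_{x\in A}E_x\big[F(X[0,T_{\Lambda_R(z)}])\big].$$
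*(ii) Let $V$ be a finite set of vertices. The loops of diameter larger than $s$ that visit $V$ and stay within $\ell^\infty$ distance $10s$ of $V$ have $\Pi$-measure at least $cs^{2-d}\operatorname{cap}(V)$.*

*Proof.* Let $S_k$ be the time of the $k$-th return of $X$ to $A$ from outside $\Lambda_R(z)$. We use the excursion decomposition of the loop measure (see [LeJ, CS], and [Lup, Section 2] for metric graphs). It says that the loops in $U$ with exactly $k$ passages contribute
$$\sum_{x\in A}E_x\big[F(X[0,T_{\Lambda_R(z)}]);\ S_k<T_U,\ X_{S_k}=x\big]\tag{2.3}$$
to the integral in (i).

For an exit point $u$ of $\Lambda_R(z)$ and $x\in A$,
$$cR^{2-d}e_A(x)\le P_u\big(\tau_A<T_{\Lambda_{2R}(z)},\,X_{\tau_A}=x\big)\le P_u\big(\tau_A<\infty,\,X_{\tau_A}=x\big)\le CR^{2-d}e_A(x).$$
Indeed, by Harnack's inequality both probabilities vary with $u$ by a bounded factor. The bounds then follow by summing against the equilibrium measure of the set of exit points, taken relative to $\Lambda_{2R}(z)$ for the lower bound. We also have $P_u(\tau_A<\infty)\le1-c$. Summing (2.3) over $k$ gives (i), because $\operatorname{cap}(\Lambda_s)\le Cs^{d-2}$.

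For (ii), cover $\mathbb Z^d$ by boxes $\Lambda_s(z)$. Split them into boundedly many classes so that the boxes $\Lambda_{8s}(z)$ within a class are disjoint. By subadditivity, some class satisfies
$$\sum_z\operatorname{cap}(V\cap\Lambda_s(z))\ge c\operatorname{cap}(V).$$
For each $z$ in this class, apply (2.3) with $k=1$, $F=1$, $A=V\cap\Lambda_s(z)$, $R=4s$ and $U=\Lambda_{8s}(z)$. The resulting sets of loops are disjoint, so their measures add up. ∎

## 3 A non-degeneracy result

The goal of this section is to show that a cluster is unlikely to cross an annulus without acquiring mass there.

**Proposition 3.1.** *For every $\eta\in(0,1)$ there exists $n_0(\eta)$ such that, for $n\ge n_0(\eta)$ and every open $U\supset\Lambda_{2Ln}$,*
$$P\big(\text{some cluster of }\mathcal L_U\text{ crosses }(n,Ln)\text{ and has mass at most }\eta n^\beta\text{ in }\Lambda_{2Ln}\big)\le C\eta^c .$$

We postpone the proof to Subsection 3.3. There we also deduce a version that keeps track of the cost of a long crossing.

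### 3.1 The mass attached to a path

For a vertex $x$, let $\gamma$ be a Brownian path from $x$ stopped at $T_{\Lambda_s(x)}$, independent of $\mathcal L$. Let $M_s(x)$ be the mass of the cluster of $x$ for the field $\ell_\gamma+\omega_{\Lambda_s(x)}$.

**Lemma 3.2.** *For $\theta\in(0,1)$ and $s\ge s_0(\theta)$, one has $P(M_s(x)\le\theta s^\beta)\le C\theta^{1/\beta}$.*

*Proof.* Put $D=\Lambda_{s/2}$ and $t=\theta^{1/\beta}$. Let
$$I=E\sum_{\mathcal C\text{ cluster of }\mathcal L_D}\mathfrak m(\mathcal C)^2\,1\{\mathfrak m(\mathcal C)\le\theta s^\beta\}.$$
By (2.1), the clusters of diameter at most $ts$ contribute at most
$$\sum_{x\in D}\ \sum_{y\in\Lambda_{ts}(x)}G(x,y)\le Ct^2s^{d+2}.$$
By Lemma 2.2, the other clusters contribute at most $Ct^{-d}\theta^2s^{2\beta}=Ct^2s^{d+2}$. Hence $I\le Ct^2s^{d+2}$.

We next bound $I$ from below. For $x\in\Lambda_{s/4}$ we have $\Lambda_{s/4}(x)\subset D\subset\Lambda_s(x)$. Let $T$ be the total local time at vertices of $\gamma$ before it leaves $\Lambda_{s/4}(x)$. For any initial segment $\gamma'$ of $\gamma$,
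$$\ell_{\gamma'}+\omega_D\le\ell_\gamma+\omega_{\Lambda_s(x)} .$$
Expanding $I$ by (2.1) and using the definition of $\mathsf p^D_{xy}$, we obtain
$$I\ge\sum_{x\in\Lambda_{s/4}}E\big[T;\,M_s(x)\le\theta s^\beta\big].$$
The summand does not depend on $x$, so it is at most $Ct^2s^2$. Kolmogorov's inequality gives $P(T\le ts^2)\le Ct$. Therefore
$$P(M_s(x)\le\theta s^\beta)\le Ct+\frac{Ct^2s^2}{ts^2}\le Ct.\qquad∎$$

### 3.2 Mass or capacity

Let $U$ be a bounded open set with finite boundary. Let $h\ge0$ be harmonic in $U$ and continuous on $\overline U$. We call the points of $\partial U$ where $h>0$ the **sources**, and we set $h=0$ outside $\overline U$.

In the next lemma the field is $\phi=h+\psi$, where $\psi$ is the zero-boundary GFF in $U$. Let $\mathcal S$ be the union of the components of $\{\phi\ne0\}\cap U$ that have a source in their closure. Then $\phi>0$ on $\mathcal S$. Given $\mathcal S$ and the values on it, $\phi$ is a zero-boundary GFF in $U\setminus\overline{\mathcal S}$.

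**Lemma 3.3.** *Let $n\ge1$, and suppose that all sources are vertices outside $\Lambda_{4k_0n+1}$. Then*
$$P\big(\mathcal S\text{ contains a vertex of }\Lambda_n\big)\le CH,\qquad\text{where}\quad H=n^{-\beta}\sum_{v\in\Lambda_{4k_0n}}h(v).$$

*Proof.* Let $A^\pm$ be the event that some path in $\{\pm\phi>0\}\cap U$ crosses $(n,k_0n)$. We bound $P(A^+)-P(A^-)$ in two ways.

First condition on $\mathcal S$. If no path in $\mathcal S$ crosses $(n,k_0n)$, then $A^+$ and $A^-$ have the same conditional probability, by symmetry of the remaining field. Otherwise $A^+$ holds, while $A^-$ has conditional probability at most $\rho(n,k_0n)\le1/4$. The second case occurs whenever $\mathcal S$ contains a vertex of $\Lambda_n$. Thus
$$P(A^+)-P(A^-)\ge\tfrac34\,P\big(\mathcal S\text{ contains a vertex of }\Lambda_n\big).\tag{3.1}$$

Next, choose a function $\chi$ with $|\chi'|\le C/n$ which equals $1$ on $[-2k_0n,2k_0n]^d$ and vanishes outside $[-3k_0n,3k_0n]^d$. The events $A^\pm$ are unchanged if $\phi$ is replaced by $\chi h+\psi$, and they have equal probabilities for the field $\psi$. The function $\chi h$ vanishes on $\partial U$. By the Cameron–Martin theorem, the total variation distance between the laws of $\chi h+\psi$ and $\psi$ is at most $\frac12\mathcal E(\chi h)^{1/2}$. Hence
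$$P(A^+)-P(A^-)\le\mathcal E(\chi h)^{1/2}.\tag{3.2}$$

Since $\mathcal E(h,\chi^2h)=0$,
$$\mathcal E(\chi h)=\frac1{2d}\int|\chi'|^2h^2\le Cn^{d-2}\max_{\Lambda_{3k_0n+1}}h^2 .$$
Away from the sources, $h$ is nonnegative and subharmonic. The mean value inequality therefore gives
$$\max_{\Lambda_{3k_0n+1}}h\le Cn^{-d}\sum_{v\in\Lambda_{4k_0n}}h(v).$$
As $\alpha-d=-\beta$, the claim follows from (3.1) and (3.2). ∎

**Lemma 3.4.** *Let $n\ge1$, $\eta\in(0,1)$ and $D=\Lambda_{3Ln/2}$. With probability at least $1-C\sqrt\eta$, every cluster of $\mathcal L_D$ that crosses $(n,Ln)$ has mass larger than $\eta n^\beta$ or capacity larger than $\eta^2n^{d-2}$.*

*Proof.* We work with the zero-boundary GFF in $D$, and go through the vertices of $D\setminus\Lambda_{Ln}$ in a fixed order. If the current vertex is not in a cluster already revealed, we reveal its cluster in two stages. In the first stage we explore the cluster, but stop at each vertex of $\Lambda_{5k_0n}$ that is reached. If some such vertex is reached, we call the step *active*, and reveal the rest of the cluster in the second stage.

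Active steps correspond to clusters crossing $(5k_0n,Ln)$. By Lemma 2.2, their expected number is at most $1$. It is therefore enough to bound the conditional probability of failure in one active step, given everything revealed up to the end of its first stage.

After a possible change of sign, we are in the setting of Lemma 3.3. The set $U$ is the unexplored region, and $\mathcal S$ is the rest of the cluster. Let $f=n^{-\beta}$ on the vertices of $\Lambda_{4k_0n}\cap U$, and $f=0$ elsewhere. Writing $\langle\cdot,\cdot\rangle$ for the sum over vertices, set
$$Y=\sum_{v\in\mathcal S}f(v)\phi_v,\qquad Q=\big\langle f,(G_U-G_{U\setminus\overline{\mathcal S}})f\big\rangle .$$
The variable $\langle f,\phi\rangle$ is Gaussian, with mean $H$ and variance $\langle f,G_Uf\rangle$. After the second stage it is conditionally Gaussian, with mean $Y$ and variance $\langle f,G_Uf\rangle-Q$. Comparing Laplace transforms gives
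$$E\exp\Big(-\frac Y\eta-\frac Q{2\eta^2}\Big)=e^{-H/\eta}.\tag{3.3}$$

Let $V$ be the vertex set of the whole cluster. Each point of $\overline{\mathcal S}$ lies on an edge with an endpoint in $V$. So from any such point, $X$ hits $V$ with probability at least $1/(2d)$. Moreover, $\|Gf\|_\infty\le Cn^{-\alpha}$. It follows that
$$Q\le\|Gf\|_\infty\sum_xf(x)P_x(X\text{ hits }\overline{\mathcal S})\le2d\,\|Gf\|_\infty^2\operatorname{cap}(V)\le Cn^{2-d}\operatorname{cap}(V).$$

If the cluster has mass at most $\eta n^\beta$ and capacity at most $\eta^2n^{d-2}$, then $Y\le\eta$ and $Q\le C\eta^2$. By (3.3), this has conditional probability at most $Ce^{-H/\eta}$. By Lemma 3.3, the cluster reaches $\Lambda_n$ with conditional probability at most $CH$. Since $\min(H,e^{-H/\eta})\le\sqrt\eta$, the proof is complete. ∎

### 3.3 Proof of Proposition 3.1

We may assume that $\eta$ is small. Set
$$\zeta=\eta^{1/100},\qquad s=\zeta^3n,\qquad\theta=\eta\zeta^{-3\beta},\qquad D=\Lambda_{3Ln/2},$$
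so that $\theta s^\beta=\eta n^\beta$. Call a loop *large* if its diameter exceeds $10s$. Let $\mathcal L'$ be the sub-soup of loops in $D$ that are not large. We exclude three events.

*Step 1.* Let $\mathcal B_1$ be the event that some large loop of $\mathcal L_U$ meets $D$ and belongs to a cluster with mass at most $\eta n^\beta$ in $\Lambda_{2Ln}$.

Cover $\Lambda_{3Ln/2+1}$ by $O(\zeta^{-3d})$ boxes $\Lambda_s(z)$. A large loop meeting $D$ makes a passage from one of these boxes to the complement of $\Lambda_{4s}(z)$. Suppose this passage starts at $x$, and let $\gamma$ be its initial part up to the exit from $\Lambda_s(x)$. Then
$$\omega_U\ge\ell_\gamma+\omega_{\Lambda_s(x)},\qquad \Lambda_s(x)\subset\Lambda_{2Ln}.$$
The loops that are not large, which determine $\omega_{\Lambda_s(x)}$, are independent of the large ones. Lemmas 2.3(i) and 3.2 thus give
$$P(\mathcal B_1)\le C\zeta^{-3d}\theta^{1/\beta}=C\eta^{1/\beta}\zeta^{-3d-3}\le C\eta^{1/10}.$$

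*Step 2.* Let $\mathcal B_2$ be the exceptional event of Lemma 3.4, with $\zeta$ in place of $\eta$. Then $P(\mathcal B_2)\le C\sqrt\zeta$.

*Step 3.* Let $\mathcal B_3$ be the event that some cluster of $\mathcal L'$ crosses $(n,Ln)$, has capacity larger than $\zeta^2n^{d-2}$, and has none of its vertices visited by a large loop of $\mathcal L_U$.

Condition on $\mathcal L'$ and apply Lemma 2.3(ii) at scale $10s$. The loops counted there lie in $\Lambda_{2Ln}\subset U$. By Lemma 2.2, the expected number of crossing clusters of $\mathcal L'$ is at most $1$. Hence
$$P(\mathcal B_3)\le\exp\big(-c\zeta^2(n/s)^{d-2}\big)\le e^{-c/\zeta}.$$

Now let $\mathcal C$ be a cluster as in the statement, and suppose that $\mathcal B_1$ and $\mathcal B_2$ fail. Then $\mathcal C$ contains no large loop meeting $D$. Take a path in $\mathcal C$ from $\Lambda_n$ to its first exit from $\Lambda_{Ln}$. The loops covering this path are not large, so they lie in $D$. Therefore $\mathcal C$ contains a cluster $\mathcal C'$ of $\mathcal L_D$ that crosses $(n,Ln)$.

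The cluster $\mathcal C'$ has no large loop, so it is also a cluster of $\mathcal L'$. Its mass for $\omega_D$ is at most $\eta n^\beta\le\zeta n^\beta$, so its capacity exceeds $\zeta^2n^{d-2}$. No large loop visits it, since such a loop would belong to $\mathcal C$. Thus $\mathcal B_3$ occurs, and the proposition follows. ∎

**Corollary 3.5.** *Let $n\ge n_0(\eta)$ and $N\ge Ln$. The expected number of clusters of $\mathcal L$ that cross $(n,N)$ and have mass at most $\eta n^\beta$ in $\Lambda_{2Ln}$ is at most*
$$C\big(\eta^c+(n/N)^\alpha\big)(n/N)^\alpha .$$

*Proof.* By Lemma 2.2, configurations with two or more crossing clusters contribute at most $C(n/N)^{2\alpha}$. It remains to bound the probability $p$ that a cluster as in the statement exists.

Write $U_j=\Lambda_{2^jn}$, and let $J$ be an integer with $2^J\ge16L$. For $j\ge J$, let $\mathcal A_j$ be the event that some loop of $\mathcal L_{U_{j+1}}\setminus\mathcal L_{U_j}$ meets $\Lambda_{2Ln}$. By Lemma 2.3(i),
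$$P(\mathcal A_j)\le C2^{-2\alpha j}.$$
Let $\mathcal D_j$ be the event that some cluster of $\mathcal L\setminus\mathcal L_{U_j}$ crosses $(2^jn+1,N)$. We interpret it as the sure event if $2^jn+1>N$. The event $\mathcal D_j$ is independent of $\mathcal L_{U_j}$ and has probability at most $C(2^jn/N)^\alpha$. It occurs whenever a cluster of $\mathcal L$ crosses $(n,N)$.

If no $\mathcal A_j$ with $j\ge J$ occurs, then $\omega_*=\omega_{U_J}$ on $\Lambda_{2Ln}$. In that case, a cluster as in the statement forces the event of Proposition 3.1 for $U=U_J$. Therefore
$$p\le C\eta^cP(\mathcal D_J)+\sum_{j\ge J}P(\mathcal A_j)P(\mathcal D_{j+1})\le C\big(\eta^c2^{\alpha J}+2^{-\alpha J}\big)(n/N)^\alpha .$$
We conclude by choosing $2^{\alpha J}$ of order $\eta^{-c/2}$. ∎

## 4 Two-point estimates

In this section we compare the neighborhood volume and the counting measure with the mass measure.

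Fix $n\ge1$ and $\eta\in(0,1)$. For a cluster $\mathcal C$ of a field $\omega$, let
$$Z_{\mathcal C}=\big\{z\in B(\mathcal C,n):\mathfrak m(\mathcal C\cap\Lambda_{5Ln}(z))>\eta n^\beta\big\}.$$
For a vertex $x\in\mathcal C$, define
$$W_x(\omega)=n^{-\alpha}\int_{Z_{\mathcal C}}\frac{1\{x\in\Lambda_{5Ln}(z)\}}{\mathfrak m(\mathcal C\cap\Lambda_{5Ln}(z))}\,dz .\tag{4.1}$$
Then $0\le W_x\le C/\eta$. The value of $W_x$ depends only on the part of $\mathcal C_x(\omega)$ within $\ell^\infty$ distance $10Ln$ of $x$, and on the values of $\omega$ there.

Our reference quantity is
$$a(n,\eta)=E\big[W_0(\omega_*+\ell_{X[0,\infty)})\big],$$
where $X$ starts at the origin and is independent of $\mathcal L$. For a lattice cluster we abbreviate $\nu_{\delta\mathcal C,\varepsilon}$ to $\nu_{\mathcal C,\varepsilon}$.

**Proposition 4.1.** *Let $r>0$, and let $f$ be Lipschitz with compact support. For all $\eta\in(0,1)$ and $0<\varepsilon\le\varepsilon_0(r)$,*
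$$\limsup_{\delta\to0}E\sum_{\mathcal C\in\mathfrak C_\delta(r)}\big|\nu_{\mathcal C,\varepsilon}(f)-a(\varepsilon/\delta,\eta)\mu_{\mathcal C}(f)\big|\le C(r,f)\big(\eta^c+\eta^{-1}\varepsilon^{1/12}\big).$$

The proof is given in Subsection 4.2. It rests on the decoupling estimate that we prove next.

### 4.1 Asymptotic independence

Let $E_{xy}$ denote expectation for the field $\omega_*+\ell_\gamma$, where $\gamma$ has law $\mathsf p_{xy}/G(x,y)$ and is independent of $\mathcal L$.

**Lemma 4.2.** *With $a=a(n,\eta)$, for all vertices $x,y$,*
$$\big|E_{xy}[(W_x-a)(W_y-a)]\big|\le C\eta^{-2}\Big(\frac n{n+|x-y|}\Big)^{1/6}.$$

*Proof.* We may assume that $t=|x-y|/n$ is larger than a suitable constant. Put
$$n_1=10Ln,\qquad n_2=t^{1/3}n,\qquad n_3=t^{2/3}n.$$
Let $\gamma^x$ be the initial part of $\gamma$ up to its exit from $\Lambda_{n_3}(x)$, and set
$$W_x'=W_x\big(\omega_{\Lambda_{n_2}(x)}+\ell_{\gamma^x}\big).$$
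Define $\gamma^y$ and $W'_y$ in the same way from the time reversal of $\gamma$.

We claim that $W_x=W'_x$ when the following two conditions hold.

- Every cluster of $\mathcal L$ that meets $\Lambda_{n_1}(x)$ is contained in $\Lambda_{n_2}(x)$.
- After the end of $\gamma^x$, the path $\gamma$ does not return to $\Lambda_{n_2+1}(x)$.

Indeed, the cluster of $x$ is the union of $\{\ell_\gamma>0\}$ and the clusters of $\mathcal L$ that meet this set. By the first condition, $\mathcal L$ and $\mathcal L_{\Lambda_{n_2}(x)}$ have the same clusters meeting $\Lambda_{n_1}(x)$. By the second, such a cluster meets $\{\ell_\gamma>0\}$ if and only if it meets $\{\ell_{\gamma^x}>0\}$. Finally, the two fields agree on $\Lambda_{n_1}(x)$. This proves the claim.

By Theorem 2.1(a), the first condition fails with probability at most $Ct^{-\alpha/3}$. The second fails with probability at most $C(n_2/n_3)^{d-2}$, by the Markov property and because $G(\cdot,y)\le CG(x,y)$ near $x$. Since $\alpha\ge1/2$,
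$$E_{xy}|W_x-W_x'|+E_{xy}|W_y-W_y'|\le C\eta^{-1}t^{-1/6}.\tag{4.2}$$

Let $a'$ be the mean of $W_x'$ when $\gamma^x$ is an unconditioned stopped Brownian path. The same argument, applied to $X[0,\infty)$, gives
$$|a-a'|\le C\eta^{-1}t^{-1/6}.\tag{4.3}$$

By the Markov property and reversibility, the law of $(\gamma^x,\gamma^y)$ has density $G(u,v)/G(x,y)$ with respect to two independent stopped Brownian paths. Here $u$ and $v$ are the endpoints of the two paths. This density is $1+O(t^{-1/3})$, by the Green's function asymptotics [LL, Theorem 4.3.1]. The soups in the disjoint boxes $\Lambda_{n_2}(x)$ and $\Lambda_{n_2}(y)$ are independent. Hence
$$E_{xy}[(W_x'-a)(W_y'-a)]=(a'-a)^2+O(\eta^{-2}t^{-1/3}).$$
Combining this with (4.2) and (4.3) proves the lemma. ∎

### 4.2 Proof of Proposition 4.1

Put $n=\varepsilon/\delta$ and $a=a(n,\eta)$. In this proof, $C$ may depend on $r$ and $f$. Let
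$$\widetilde\nu_{\mathcal C}(f)=\delta^\beta\sum_{x\in\mathcal C\cap\mathbb Z^d}|\phi_x|W_xf(\delta x).$$
By (2.1) and Lemma 4.2,
$$E\sum_{\mathcal C}\big(\widetilde\nu_{\mathcal C}(f)-a\mu_{\mathcal C}(f)\big)^2=\delta^{d+2}\sum_{x,y}f(\delta x)f(\delta y)G(x,y)E_{xy}[(W_x-a)(W_y-a)]\le C\eta^{-2}\varepsilon^{1/6}.$$
By Lemma 2.2, the expected number of $\mathcal C\in\mathfrak C_\delta(r)$ for which $\delta\mathcal C$ meets the support of $f$ is bounded. The Cauchy–Schwarz inequality then gives
$$E\sum_{\mathcal C\in\mathfrak C_\delta(r)}\big|\widetilde\nu_{\mathcal C}(f)-a\mu_{\mathcal C}(f)\big|\le C\eta^{-1}\varepsilon^{1/12}.\tag{4.4}$$

We now compare $\widetilde\nu_{\mathcal C}$ with $\nu_{\mathcal C,\varepsilon}$. A change of variables and (4.1) give
$$\nu_{\mathcal C,\varepsilon}(f)=\varepsilon^{-\alpha}\delta^d\int_{B(\mathcal C,n)}f(\delta z)\,dz,\qquad\widetilde\nu_{\mathcal C}(f)=\varepsilon^{-\alpha}\delta^d\int_{Z_{\mathcal C}}\bar f_{\mathcal C}(z)\,dz .$$
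Here $\bar f_{\mathcal C}(z)$ is the average of $f(\delta x)$ over $x\in\mathcal C\cap\Lambda_{5Ln}(z)$, with weights $|\phi_x|$. Thus $|\bar f_{\mathcal C}(z)-f(\delta z)|\le C\varepsilon$. Both integrands vanish outside a deterministic set of volume $C\delta^{-d}$.

Fix $z$, and let $z'$ be a nearest vertex. For small $\delta$, any $\mathcal C\in\mathfrak C_\delta(r)$ with $z\in B(\mathcal C,n)$ crosses $(z';2n,r/(3\delta))$. By Lemma 2.2 and Theorem 2.1(a), the expected number of such clusters is at most $C\varepsilon^\alpha$.

If in addition $z\notin Z_{\mathcal C}$, then $\mathcal C$ has mass at most $\eta n^\beta$ in $\Lambda_{4Ln}(z')$. By Corollary 3.5, applied with $2n$ in place of $n$, the expected number of these clusters is at most $C(\eta^c+\varepsilon^\alpha)\varepsilon^\alpha$. Integrating over $z$, we obtain
$$E\sum_{\mathcal C\in\mathfrak C_\delta(r)}\big|\nu_{\mathcal C,\varepsilon}(f)-\widetilde\nu_{\mathcal C}(f)\big|\le C(\varepsilon+\eta^c+\varepsilon^\alpha).$$
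Together with (4.4), this proves the proposition. ∎

### 4.3 The counting measure

**Lemma 4.3.** *For bounded $f$ with compact support, $E\sum_{\mathcal C}\big(\lambda_{\mathcal C}(f)-\kappa\mu_{\mathcal C}(f)\big)^2\to0$ as $\delta\to0$.*

*Proof.* Put $u_x=\operatorname{sgn}\phi_x-\kappa\phi_x$. Since the signs of the clusters are independent, the expectation in question is the variance of $\delta^\beta\sum_xf(\delta x)u_x$.

The variable $u_x$ is an odd function of $\phi_x$. By the choice of $\kappa$, it is orthogonal to $\phi_x$. Its Hermite expansion therefore starts in degree three, and $|E[u_xu_y]|\le CG(x,y)^3$. Hence the variance is at most $C(f)\,\delta^2\log(1/\delta)$. ∎

## 5 Sharp one-point estimates

Proposition 4.1 leaves open the possibility that $a(n,\eta)$ oscillates with $n$. We rule this out by keeping $\varepsilon$ fixed and letting $\delta$ tend to zero continuously.

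**Proposition 5.1.** *There exists $c_0\in(0,\infty)$ such that, for $r$, $f$ and $\varepsilon$ as in Proposition 4.1,*
$$\limsup_{\delta\to0}E\sum_{\mathcal C\in\mathfrak C_\delta(r)}\big|c_0\nu_{\mathcal C,\varepsilon}(f)-\mu_{\mathcal C}(f)\big|\le C(r,f)\,\varepsilon^c.\tag{5.1}$$

*Proof.* Fix a Lipschitz function $f_0\ge0$ with compact support and integral $1$. Put
$$m_\delta=E\sum_{\mathcal C\in\mathfrak C_\delta(1)}\mu_{\mathcal C}(f_0),\qquad b_\delta(\varepsilon)=E\sum_{\mathcal C\in\mathfrak C_\delta(1)}\nu_{\mathcal C,\varepsilon}(f_0).$$
We first show that both quantities converge as $\delta\to0$. By Theorem 2.1(c),
$$E\sum_{\mathcal C\in\mathfrak C_\delta(1)}\lambda_{\mathcal C}(f_0)=\delta^{-\alpha}P(\operatorname{diam}\mathcal C_0>1/\delta)\cdot\delta^d\sum_xf_0(\delta x)\longrightarrow\xi .$$
Lemmas 4.3 and 2.2 and the Cauchy–Schwarz inequality then give $m_\delta\to\xi/\kappa$.

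For any compact $K$, the level set $\{\operatorname{dist}(\cdot,K)=\varepsilon\}$ has zero volume. This is because the distance function has a gradient of norm one almost everywhere off $K$. Hence $K\mapsto\nu_{K,\varepsilon}$ is continuous for the Hausdorff distance.

By Theorem 2.1(b), the part of $b_\delta(\varepsilon)$ coming from $\mathfrak C_\delta(R,1)$ therefore converges. Here uniform integrability follows from the $L^2$ bound in Lemma 2.2. For large $R$, the remaining clusters contribute at most $CR^{-\alpha}$, by Lemma 2.2 and Theorem 2.1(a). So $b_\delta(\varepsilon)$ has a finite limit $b(\varepsilon)$.

Next, let $z'$ be a vertex nearest to $z/\delta$. For small $\delta$, a cluster crossing $(z';\varepsilon/(4\delta),2/\delta)$ belongs to $\mathfrak C_\delta(1)$ and satisfies $z\in B(\delta\mathcal C,\varepsilon)$. The lower bound in Theorem 2.1(a) thus gives $b(\varepsilon)\ge c$.

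As $\delta\to0$, the ratio $n=\varepsilon/\delta$ runs through all large real numbers. Proposition 4.1 therefore yields
$$\limsup_{n\to\infty}\big|a(n,\eta)-\kappa b(\varepsilon)/\xi\big|\le C\big(\eta^c+\eta^{-1}\varepsilon^{1/12}\big).\tag{5.2}$$
The term $a(n,\eta)$ does not depend on $\varepsilon$. Using (5.2) for two values $\varepsilon,\varepsilon'$, we get
$$\limsup_{\varepsilon,\varepsilon'\to0}|b(\varepsilon)-b(\varepsilon')|\le C\eta^c$$
for every $\eta$. Hence $b(\varepsilon)$ converges to some $b\in(0,\infty)$ as $\varepsilon\to0$.

Set $c_0=\xi/(\kappa b)$. Letting $\varepsilon\to0$ in (5.2) gives
$$\limsup_{n\to\infty}|a(n,\eta)-1/c_0|\le C\eta^c .$$
By (2.2) and Lemma 2.2, $E\sum_{\mathcal C\in\mathfrak C_\delta(r)}|\mu_{\mathcal C}(f)|\le C(r,f)$. We may thus replace $a(\varepsilon/\delta,\eta)$ by $1/c_0$ in Proposition 4.1. The choice $\eta=\varepsilon^{1/24}$ proves (5.1). ∎

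## 6 Proofs of the main results

### 6.1 Existence of Minkowski content

Let $\mathcal F$ be a countable family of nonnegative, compactly supported Lipschitz functions whose span is uniformly dense on every cube. We include in $\mathcal F$, for each integer $R$, a function equal to $1$ on $[-R,R]^d$.

Apply (5.1) at two radii $\varepsilon'<\varepsilon$, and pass to the limit with Theorem 2.1(b) and Fatou's lemma. This gives
$$E\sum_{K\in\mathfrak K(R,r)}\big|\nu_{K,\varepsilon}(f)-\nu_{K,\varepsilon'}(f)\big|\le C(r,f)\,\varepsilon^c .$$
The right-hand side is summable along $\varepsilon_k=e^{-\sqrt k}$. Hence, almost surely, $\nu_{K,\varepsilon_k}(f)$ has a finite limit for all $K\in\mathfrak K$ and all $f\in\mathcal F$.

For $\varepsilon_{k+1}\le\varepsilon\le\varepsilon_k$ and $f\in\mathcal F$,
$$(\varepsilon_{k+1}/\varepsilon_k)^\alpha\,\nu_{K,\varepsilon_{k+1}}(f)\le\nu_{K,\varepsilon}(f)\le(\varepsilon_k/\varepsilon_{k+1})^\alpha\,\nu_{K,\varepsilon_k}(f).$$
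Since $\varepsilon_{k+1}/\varepsilon_k\to1$, the measures $\nu_{K,\varepsilon}$ converge weakly as $\varepsilon\to0$. The limit $\nu_K$ is a finite measure carried by $K$.

### 6.2 Relating Minkowski content with the lattice measures

For fixed $\varepsilon$, the family $\{(\delta\mathcal C,\nu_{\mathcal C,\varepsilon})\}_{\mathcal C\in\mathfrak C_\delta(R,r)}$ converges in law to $\{(K,\nu_{K,\varepsilon})\}_{K\in\mathfrak K(R,r)}$. As $\varepsilon\to0$, the latter converges a.s. to $\{(K,\nu_K)\}$.

By (5.1), $\mu_{\mathcal C}$ is close to $c_0\nu_{\mathcal C,\varepsilon}$ in probability, simultaneously for all these clusters, when first $\delta\to0$ and then $\varepsilon\to0$. By Lemma 4.3, $\lambda_{\mathcal C}$ is close to $\kappa\mu_{\mathcal C}$. The signs are independent of all these objects. The approximation theorem [Bil, Theorem 3.2] therefore gives
$$\big\{(\delta\mathcal C,\sigma_{\mathcal C},\mu_{\mathcal C},\lambda_{\mathcal C})\big\}_{\mathcal C\in\mathfrak C_\delta(R,r)}\xrightarrow{\ \rm w\ }\big\{(K,\sigma_K,c_0\nu_K,\kappa c_0\nu_K)\big\}_{K\in\mathfrak K(R,r)}.\tag{6.1}$$

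*Proof of Theorem 1.1.* It remains to exclude atoms and to identify the support. By (2.1), (6.1) and Fatou's lemma,
$$E\sum_{K\in\mathfrak K(R,r)}\nu_K\otimes\nu_K\big(\{(z,w):|z-w|<t\}\big)\le C(R)\,t^2 .$$
Letting $t\to0$ shows that there are no atoms.

Now fix $z\in\mathbb Q^d$ and a rational $t>0$. Consider the event that some $K\in\mathfrak K(R,r)$ meets $z+(-t/2,t/2)^d$, is not contained in $z+[-2Lt,2Lt]^d$, and satisfies
$$c_0\nu_K\big(z+[-3Lt,3Lt]^d\big)<\eta t^\beta .$$
These are open conditions on $(K,\nu_K)$. By (6.1) and Proposition 3.1 with $n=t/\delta$, this event has probability at most $C\eta^c$.

Let $\eta\to0$, and take the union over $z$, $t$ and rational $R,r$. Almost surely, $\nu_K(z+[-3Lt,3Lt]^d)>0$ whenever $K$ satisfies the first two conditions. Every $K\in\mathfrak K$ has positive diameter, so each of its points lies in arbitrarily small cubes of this kind. Hence $\nu_K$ has support $K$. ∎

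### 6.3 The excursion decomposition

*Proof of Theorem 1.2.* Fix a compact set $A$. Let $f$ be supported in $A$ with $|f|\le1$, and let $R$ be large. We claim that, for $\delta\le r\le1$,
$$E\sum_{\mathcal C\notin\mathfrak C_\delta(R,r)}|\mu_{\mathcal C}(f)|^2\le C(A)\big(r^2+R^{-\alpha/2}\big).\tag{6.2}$$
By (2.1), clusters with $\operatorname{diam}(\delta\mathcal C)\le r$ contribute at most
$$\delta^{d+2}\sum_{x:\,\delta x\in A}\ \sum_{y\in\Lambda_{r/\delta}(x)}G(x,y)\le C(A)\,r^2.$$
Clusters that leave $(-R,R)^d$ contribute only on an event of probability at most $C(A)R^{-\alpha}$. Moreover, Jensen's inequality for the signs gives
$$E\Big(\sum_{\mathcal C}\mu_{\mathcal C}(|f|)^2\Big)^2\le E\,\Phi_\delta(|f|)^4\le C(A).$$
So (6.2) follows from the Cauchy–Schwarz inequality.

Put
$$\Phi_\delta^{R,r}=\sum_{\mathcal C\in\mathfrak C_\delta(R,r)}\sigma_{\mathcal C}\mu_{\mathcal C},\qquad\Phi^{R,r}=c_0\sum_{K\in\mathfrak K(R,r)}\sigma_K\nu_K .$$
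For $\chi\in C_c^\infty$, apply (6.2) to $f(z)=\chi(z)e^{-ik\cdot z}$, and integrate against the finite measure $(1+|k|^2)^{-s}dk$. Since the signs are independent,
$$E\big\|\chi(\Phi_\delta-\Phi_\delta^{R,r})\big\|_{H^{-s}}^2=E\sum_{\mathcal C\notin\mathfrak C_\delta(R,r)}\|\chi\mu_{\mathcal C}\|^2_{H^{-s}}\le C(\chi,s)\big(r^2+R^{-\alpha/2}\big).\tag{6.3}$$

For finite measures on a compact set, weak convergence implies convergence in $H^{-s}$. Thus (6.1) gives $\Phi_\delta^{R,r}\to\Phi^{R,r}$ in law. In the same way, (2.2), (6.1) and Fatou's lemma give
$$E\sum_{K\in\mathfrak K}\|\chi\nu_K\|^2_{H^{-s}}<\infty .$$
Given $\mathfrak K$, the series $\sum_K\sigma_K\chi\nu_K$ has independent centered terms in a Hilbert space. It therefore converges a.s. and in $L^2$, and its sum does not depend on the enumeration. In particular, $\Phi^{R,r}\to\Phi$ as $R\to\infty$ and $r\to0$.

We now apply [Bil, Theorem 3.2] once more, using (6.3) and the continuity of restriction noted in Subsection 2.3. It shows that $\Phi_\delta\to\Phi$ in law, jointly with (6.1). This proves (ii).

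Finally, for $f\in C_c^\infty$ the variable $\Phi_\delta(f)$ is centered Gaussian, and its variance tends to $\iint f(z)\mathcal G(z,w)f(w)\,dz\,dw$. Hence $\Phi$ is the GFF, which completes the proof of (i). ∎

### 6.4 Cluster volumes and near-critical level sets

*Proof of Theorem 1.3.* Let $f_0$ be as in Section 5. For $t>0$, set
$$\Theta_\delta(t)=E\sum_{\mathcal C}\lambda_{\mathcal C}(f_0)1\{\lambda_{\mathcal C}(\mathbb R^d)\ge t\}=\delta^{-\alpha}P\big(|\mathcal C_0|\ge t\delta^{-\beta}\big)\cdot\delta^d\sum_xf_0(\delta x).$$
We first discard the clusters outside $\mathfrak C_\delta(R,r)$. By Theorem 2.1(c), clusters leaving $(-R,R)^d$ contribute at most $CR^{-\alpha}$. For clusters with $\operatorname{diam}(\delta\mathcal C)\le r$, bound the indicator by $\lambda_{\mathcal C}(\mathbb R^d)/t$. Since
$$P(y\in\mathcal C_x)=E[\operatorname{sgn}\phi_x\operatorname{sgn}\phi_y]\le CG(x,y),$$
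these clusters contribute at most $Cr^2/t$ when $\delta\le r$.

The sum $\sum_{\mathcal C\in\mathfrak C_\delta(R,r)}\lambda_{\mathcal C}(f_0)$ is bounded in $L^{4/3}$. This follows from Hölder's inequality, because the number of terms is bounded in $L^2$ and $\sum_{\mathcal C}\lambda_{\mathcal C}(f_0)^2$ is bounded in $L^1$.

For all $t$ outside a countable set, a.s. no $K\in\mathfrak K$ has $\kappa c_0\operatorname{Cont}_\beta(K)=t$. For such $t$, (6.1) and the bounds above give
$$\Theta_\delta(t)\longrightarrow\Theta(t):=\kappa c_0\,E\sum_{K\in\mathfrak K}\nu_K(f_0)1\{\kappa c_0\operatorname{Cont}_\beta(K)\ge t\}<\infty .$$
By Theorem 1.1, $\Theta(t)>0$ for small $t$. Fix such a $t$ outside the countable set, and put $\delta=(t/n)^{1/\beta}$. Then
$$n^{\alpha/\beta}P(|\mathcal C_0|\ge n)\longrightarrow t^{\alpha/\beta}\Theta(t).$$
Since $\alpha/\beta=(d-2)/(d+2)$, this is the claim. ∎

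*Proof of Corollary 1.4.* Let $u_\delta(x)=-t\delta^\alpha\chi(\delta x)$ on vertices, extended linearly along edges. For small $\delta$, the components in question are the positive clusters of $\phi+u_\delta$ with the stated size and location.

The law of $\phi+u_\delta$ has density $\exp\big(\mathcal E(u_\delta,\phi)-\frac12\mathcal E(u_\delta)\big)$ with respect to the law of $\phi$. Since $\alpha+2=\beta$, summation by parts gives $\mathcal E(u_\delta,\phi)=t\Phi_\delta(g_\delta)$. Here the functions $g_\delta$ have a common compact support and converge uniformly to $g$. The densities are thus bounded in $L^2$, and the claim follows from Theorem 1.2(ii). ∎

### 6.5 Invariance

Since the measures are functions of the sets, they inherit the symmetries of $\mathfrak K$.

**Corollary 6.1.** *Let $\Psi$ be a Möbius map with conformal factor $|\Psi'|$. Then $\{(\Psi(K),\Psi_*(|\Psi'|^\beta\nu_K))\}_{K\in\mathfrak K}$ has the same law as $\{(K,\nu_K)\}_{K\in\mathfrak K}$.*

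*Proof.* By Theorem 2.1(a), a given point a.s. belongs to no $K\in\mathfrak K$. Apply this to the poles of $\Psi$ and $\Psi^{-1}$. Theorem 2.1(b) then shows that $\Psi(\mathfrak K)$ has the law of $\mathfrak K$.

It remains to check that $\nu_{\Psi(K)}=\Psi_*(|\Psi'|^\beta\nu_K)$. Fix $z\in K$ and $\theta\in(0,1)$. In a small enough neighborhood of $z$, and for small $\varepsilon$, the preimage of $B(\Psi(K),\varepsilon)$ lies between the two sets $B(K,(1\pm\theta)\varepsilon/|\Psi'(z)|)$. The Jacobian of $\Psi$ is $|\Psi'|^d$. So the content there is multiplied by $|\Psi'(z)|^{d-\alpha}(1+O(\theta))$. Since $d-\alpha=\beta$, we conclude by taking a partition of unity and letting $\theta\to0$. ∎
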